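\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Zero entropy in isotopy classes]{Diffeomorphisms of zero entropy in isotopy classes on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37B40; Secondary 37C05, 37D15, 57R65}
\keywords{adding machine, chain recurrent point, filtration, ideal class, isotopy, Morse--Smale diffeomorphism, topological entropy}

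\begin{abstract}
Let $f$ be a diffeomorphism of a closed simply connected manifold of dimension $n\ge6$ whose eigenvalues on homology are roots of unity. An ideal class obstruction may prevent $f$ from being isotopic to a Morse--Smale diffeomorphism, and Shub asked whether its isotopy class still contains a diffeomorphism of zero topological entropy. We prove that it always contains one of class $C^n$. For $n\ge12$ it contains one of class $C^\infty$, whose chain recurrent set consists of countably many periodic orbits and finitely many adding machines. Thus, in these dimensions, homology alone decides which isotopy classes contain $C^\infty$ diffeomorphisms of zero entropy.
\end{abstract}

\maketitle

\section{Introduction}
For a continuous self-map $f$ of a compact metric space, $h(f)$ stands for the topological entropy and $CR(f)$ for the set of \emph{chain recurrent} points, that is, points lying on a periodic $\epsilon$-pseudo-orbit for every $\epsilon>0$. Manifolds and diffeomorphisms are $C^\infty$ unless another class is named, and simply connected spaces are connected. A self-homotopy equivalence of a compact manifold is \emph{quasi-unipotent} if all its eigenvalues on complex homology are roots of unity.

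By Yomdin's theorem~\cite{Y} and Kronecker's theorem on algebraic integers, a $C^\infty$ diffeomorphism of zero entropy is quasi-unipotent. This paper is about the converse, up to isotopy, on closed simply connected manifolds of dimension $n\ge6$.

The problem of finding the simplest diffeomorphisms in an isotopy class goes back to~\cite{Sh74} and~\cite{SS}. Shub and Sullivan~\cite{SS} and Franks and Shub~\cite{FS} settled the Morse--Smale case. A quasi-unipotent $f$ is isotopic to a Morse--Smale diffeomorphism exactly when an obstruction $\chi(f)$ vanishes. The obstruction group was computed by Lenstra~\cite{Le} in terms of ideal classes of cyclotomic fields, and it is not zero. So there are isotopy classes in which the infimum of the entropy is zero but which contain no Morse--Smale diffeomorphism. In~\cite{Sh06} Shub asks whether these classes contain diffeomorphisms of zero entropy. We know of no earlier answer, in any class of smoothness. For recent work on minimizing entropy on particular manifolds see~\cite{FL}, \cite{Th}, \cite{WW}.

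We answer the question affirmatively. In Section~\ref{s:finite} we prove that every quasi-unipotent diffeomorphism of a closed simply connected manifold of dimension $n\ge6$ is isotopic to a $C^n$ diffeomorphism of zero entropy (Theorem~\ref{t:finite}). In Section~\ref{s:smooth} we obtain a $C^\infty$ diffeomorphism when $n\ge12$, and describe its chain recurrent set (Theorem~\ref{t:smooth}). We do not reach $C^\infty$ for $6\le n\le11$.

The plan resembles that of Krupski, Omiljanowski and Ungeheuer~\cite{KOU}. They compose a map of a polyhedron with a squeeze that turns a filtration into a nest of trapping regions. This cuts the chain recurrent set into small pieces, and doing so at all scales makes it zero-dimensional. They then carry the result from a retract to a larger space. For diffeomorphisms, squeezing along a filtration by handles is older~\cite{SS}. In Section~\ref{s:cob} a squeeze leaves only finitely many chain recurrent points outside a small attractor which carries $\chi(f)$. The arithmetic of Section~\ref{s:mod} shows that the obstruction can be handed on, unchanged, from this attractor to a cycle of smaller copies of it (Section~\ref{s:model}). We repeat this at all scales. Where~\cite{KOU} uses a Baire category argument, we use estimates that keep the limit differentiable.

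Sections~\ref{s:mod} and~\ref{s:cob} include a relative form of the theorem of~\cite{SS} and~\cite{FS}, which we prove for completeness. Spreading an isotopy along a long cycle of balls, as in Section~\ref{s:finite}, is an idea of Bowen and Franks~\cite{BoF} and Franks and Young~\cite{FY}. Gaining smoothness from a H\'enon-like thickening of a non-invertible map, as in Section~\ref{s:smooth}, is an idea of Gambaudo, van Strien and Tresser~\cite{GST}. We use a flat critical point in place of their renormalization fixed point.

\section{Some general properties}
Throughout this section, except in Lemma~\ref{l:hyp}, $f$ is a continuous self-map of a compact metric space.

\begin{proposition}[\cite{BF}]\label{p:BF}
If $U$ is open, $f(\overline U)\subset U$, $x\notin U$ and $f(x)\in U$, then $x\notin CR(f)$.
\end{proposition}

The next facts are standard~\cite{BC}, \cite{Wa} and will be used without comment.

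\begin{fact}
The set $CR(f)$ is closed and carries every invariant probability measure. Moreover,
$$f(CR(f))=CR(f)=CR(f^m)=CR(f|CR(f))\quad\text{for }m\ge1.$$
The entropy $h(f)$ is the supremum of the entropies of ergodic measures, and it is finite for a $C^1$ map of a compact manifold.
\end{fact}

\begin{lemma}\label{l:pseudo}
Let $U$ be open and let $Z$ be the set of points of $CR(f)$ whose forward orbits miss $U$. For every open $O\supset Z$ there is $\gamma>0$ such that each periodic $\gamma$-pseudo-orbit missing $U$ lies in $O$.
\end{lemma}

\begin{proof}
Otherwise there are periodic $\gamma_l$-pseudo-orbits missing $U$, with $\gamma_l\to0$, which contain points $x_l\notin O$ converging to some $x\notin O$. Then $x\in CR(f)$. The point $f^m(x)$ is the limit of the $m$-th successors of the $x_l$, so it is not in $U$. Hence $x\in Z$, a contradiction.
\end{proof}

\begin{lemma}\label{l:hyp}
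Let $Z$ be a finite invariant set of hyperbolic periodic points of a diffeomorphism $F$ of $\R^d$. There are an arbitrarily small neighborhood $O$ of $Z$ and $\gamma>0$ with the following property. If $R(u,u')$ is $\gamma$-close to $F(u)$ in the $C^1$ norm on $O\times O$, then only finitely many sequences $(u_s)_{s\in\Z}$ in $O$ satisfy $u_{s+1}=R(u_s,u_{s-1})$ for all $s$.
\end{lemma}

\begin{proof}
Let $O$ be a union of small balls centered at the points of $Z$. Each such sequence follows one of the finitely many orbits $(p_s)$ in $Z$. By hyperbolicity, the operator $(v_s)\mapsto(v_{s+1}-DF(p_s)v_s)$ is invertible on bounded sequences. The difference of two sequences following the same orbit lies in the kernel of a small perturbation of this operator, so it vanishes.
\end{proof}

\section{Quasi-unipotent modules}\label{s:mod}
By a \emph{module} we mean a $\Z[t,t^{-1}]$-module which is finitely generated as an abelian group and is annihilated by $(t^m-1)^a$ for some $m,a\ge1$. A \emph{lattice} is a module which is free as an abelian group. Put $\Pi_m=\Z[t]/(t^m-1)$. A lattice is \emph{triangular} if it has a finite filtration whose quotients are of the form $\Pi_m$.

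Let $\mathcal G$ be the Grothendieck group of modules, taken with respect to short exact sequences and divided by the classes of all $\Pi_m$. Note that $\Z[t]/(t^m+1)$ has class $[\Pi_{2m}]-[\Pi_m]=0$. Every module is a quotient of a triangular lattice $(\Z[t]/(t^m-1)^a)^r$, and the kernel is a lattice. By the resolution theorem for Grothendieck groups, we get the same group $\mathcal G$ if we use lattices only.

A quasi-unipotent homotopy equivalence $f$ of $X$ makes the integral homology groups into modules, with $t=f_*$. The obstruction of~\cite{FS} is
$$\chi(f)=\sum_i(-1)^i[H_i(X)]\in\mathcal G.$$
The first lemma is a variant of the algebra in that paper.

\begin{lemma}\label{l:cores}
If $E$ is a lattice and $[E]=0$, then $E$ embeds in a triangular lattice with triangular quotient.
\end{lemma}

\begin{proof}
For lattices, write $E\le E'$ if $E$ embeds in $E'$ with triangular quotient. This relation is transitive, and by taking a pushout we see that two lattices lying above a common one have a common upper bound. So having a common upper bound is an equivalence relation $\sim$, compatible with direct sums. We must show that $E\sim0$.

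Every lattice $C$ embeds in a triangular lattice $P$ so that $P/C$ is a lattice: write the $\Z$-dual of $C$ as a quotient of a triangular lattice, and dualize. A lattice $Q$ has the free resolution
$$0\to Q\otimes_\Z\Z[t^{\pm1}]\to Q\otimes_\Z\Z[t^{\pm1}]\to Q\to0.$$
Hence $\Ext^2(P/C,A)=0$, and $\Ext^1(P,A)\to\Ext^1(C,A)$ is onto for every $A$.

Let $0\to A\to B\to C\to0$ be an exact sequence of lattices. By the above, it is the restriction of an extension $0\to A\to A'\to P\to0$. In particular, the inclusion $A\to A'$ extends to $B$, so the pushout of $B$ and $A'$ over $A$ is $A'\oplus C$. Thus $B\le A'\oplus C$ and $A\oplus C\le A'\oplus C$, which gives $B\sim A\oplus C$.

As a special case, $C\oplus P/C\sim P\sim0$. So the equivalence classes form a group, and sending a lattice to its class defines a homomorphism on $\mathcal G$. Therefore $[E]=0$ implies $E\sim0$.
\end{proof}

For a module $E$, let $V_NE$ be the group $E^N$ with
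$$t(e_1,\dots,e_N)=(te_N,e_1,\dots,e_{N-1}).$$
This is the homology of a cycle of $N$ domains whose return map induces $E$. The functor $V_N$ is exact and $V_N\Pi_m=\Pi_{mN}$, so it acts on $\mathcal G$. We call a lattice $E$ \emph{self-similar} if $[V_NE]=[E]$ for infinitely many odd $N$.

\begin{lemma}\label{l:self}
Every element of $\mathcal G$ is a finite sum of classes of self-similar lattices.
\end{lemma}

\begin{proof}
Let $\mathcal O_m=\Z[\zeta]$, where $t$ acts as the primitive $m$-th root of unity $\zeta$. Every module has a finite filtration with quotients of the form $\mathcal O_m$ or $\mathcal O_m/\mathfrak p$, where $\mathfrak p$ is a maximal ideal. The lattice $\Pi_m$ has a filtration whose quotients are the $\mathcal O_l$ with $l\mid m$. By induction, $[\mathcal O_m]=0$.

For a nonzero ideal $\mathfrak a$, the element $[\mathfrak a]=-[\mathcal O_m/\mathfrak a]$ depends only on the ideal class of $\mathfrak a$. Counting composition factors gives $[\mathfrak{ab}]=[\mathfrak a]+[\mathfrak b]$. So we have homomorphisms from the class groups of the $\mathcal O_m$ to $\mathcal G$, and their images generate $\mathcal G$. Let $c$ be the class number of $\mathcal O_m$. Each ideal class contains a product of maximal ideals $\mathfrak p$ not dividing $2c$. It suffices to show that such a $\mathfrak p$ is self-similar.

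The order $q$ of the field $\mathbb F=\mathcal O_m/\mathfrak p$ is odd and prime to $c$. Let $N$ be any of the infinitely many powers of $q$ with $N\equiv1\pmod c$. Since $\zeta^N=\zeta$ in $\mathbb F$,
$$V_N\mathbb F=\mathbb F[t]/(t^N-\zeta)=\mathbb F[t]/(t-\zeta)^N.$$
This module has $N$ composition factors, all isomorphic to $\mathbb F$. Hence $[V_N\mathbb F]=N[\mathbb F]=[\mathbb F]$, and the same equality holds for $[\mathfrak p]=-[\mathbb F]$.
\end{proof}

\section{Cobordisms}\label{s:cob}
Let $X$ be a compact simply connected manifold of dimension $n\ge6$ whose boundary components are simply connected. Divide the components into two possibly empty sets $\partial_-X$ and $\partial_+X$. Let $f$ be a diffeomorphism of $X$ which preserves $\partial_\pm X$ and makes the groups $H_i(X,\partial_-X)$ into modules. We then call $(X,f)$ \emph{admissible} and put
$$\chi(X,f)=\sum_i(-1)^i[H_i(X,\partial_-X)].$$

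Morse functions on $X$ take values in $[0,1]$, equal $0$ exactly on $\partial_-X$ and $1$ exactly on $\partial_+X$, and have no critical points on the boundary. We say that $(X,f)$ is \emph{tame} if $f$ is isotopic to a diffeomorphism preserving a Morse function. The isotopy is allowed to move the boundary.

We use three classical theorems.
\begin{itemize}
\item (Hudson~\cite{Hu}.) Let $\partial_-X$ be connected, $2\le k\le n-3$, and let $(X,\partial_-X)$ be $(k-1)$-connected. If $D$ is a finite disjoint union of $k$-discs, then every map $(D,\partial D)\to(X,\partial_-X)$ is homotopic to a proper embedding, and homotopic proper embeddings are ambient isotopic.
\item (Smale, see~\cite{Mi}.) A simply connected $h$-cobordism of dimension at least $6$ is a product.
\item (Cerf~\cite{Ce}.) If $V$ is closed and simply connected and $\dim V\ge5$, then every diffeomorphism of $V\times[0,1]$ preserving each end is isotopic to a level-preserving one.
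\end{itemize}

\begin{lemma}\label{l:split}
Let $(X,f)$ be admissible. Suppose that $f$ permutes finitely many disjoint proper embeddings of $(D^k,\partial D^k)$ in $(X,\partial_-X)$, where $0\le k\le n-3$. If $k=1$, suppose that these arcs join the components of $\partial_-X$ into a tree. Let $X_0$ be the union of a collar of $\partial_-X$ and of handles around the discs, and put $X'=\overline{X\setminus X_0}$ and $\partial_-X'=X'\cap X_0$.

After an isotopy, $f$ preserves $X'$, the pair $(X',f)$ is admissible, and $\chi(X',f)=\chi(X,f)$. If $(X',f)$ is tame, so is $(X,f)$. The same holds for discs attached to $\partial_+X$.
\end{lemma}

\begin{proof}
By uniqueness of collars and tubular neighborhoods, and because discs are contractible, we can isotope $f$ to be a product on the collar and to permute the handles $D^k\times D^{n-k}$ by linear isometries of the factors. Then $f$ preserves the standard Morse function on $X_0$. An isotopy of $f|X'$ extends over a collar between $X_0$ and $X'$ in a level-preserving way. This proves the assertion on tameness.

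The discs have codimension at least three, so $X'$ and its boundary components are simply connected. The handles, whether attached to $\partial_-X$ or to $\partial_+X$, contribute a sum of modules $\Z[t]/(t^m\pm1)$ to the exact sequence of a triple. So the new homology groups are modules and $\chi$ does not change.
\end{proof}

\begin{proposition}\label{p:tame}
An admissible pair with $\chi(X,f)=0$ is tame.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{l:split} repeatedly, writing $X$ for $X'$ each time.

\emph{Step 1.} Isotope $f$ to fix an interior point and apply the lemma with $k=0$. Join the new boundary sphere by an arc to each other component of $\partial_-X$. Since $X$ is simply connected, $f$ permutes these arcs after an isotopy, and we apply the lemma with $k=1$. Do the same for $\partial_+X$. Now both $\partial_\pm X$ are nonempty and connected.

\emph{Step 2.} Let $k$ be the lowest degree with $H_k(X,\partial_+X)\ne0$. Then $k\ge2$; suppose that $k\le n-4$. By duality this group is a module, so it contains $z\ne0$ with $t^mz=z$ for some $m$. By the theorems of Hurewicz and Hudson, $z,tz,\dots,t^{m-1}z$ are represented by disjoint embedded discs, which $f$ permutes after an isotopy. The lemma replaces $H_k(X,\partial_+X)$ by its quotient by the submodule generated by $z$, and the lower groups remain zero.

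Modules are Noetherian, so after finitely many steps $H_k(X,\partial_+X)=0$ for all $k\le n-4$. By duality, $H_i(X,\partial_-X)=0$ for $i\ge4$, and $H_3(X,\partial_-X)$ is a lattice.

Next, kill $H_2(X,\partial_-X)$ in the same way, by $2$-discs attached to $\partial_-X$. Each step extends $H_3(X,\partial_-X)$ by a lattice and leaves the higher groups zero. In the end the only homology of $(X,\partial_-X)$ is a lattice $E=H_3(X,\partial_-X)=\pi_3(X,\partial_-X)$, and $[E]=0$.

\emph{Step 3.} We show that $E$ can be replaced by any $E'\supset E$ with $E'/E\simeq\Pi_m$. Such an extension is determined by $e=(t^m-1)y\in E$, where $y$ lifts the generator of $\Pi_m$.

Choose disjoint small three-dimensional half-balls $\Delta_0,\dots,\Delta_{m-1}$, each with one face in $\partial_-X$ and with a proper $2$-disc $D_l$ as the other face. Isotope $f$ so that it permutes them cyclically, with $f^m$ the identity on them. There is a homotopy of $(D_0,\partial D_0)$ in $(X,\partial_-X)$ which starts and ends at the inclusion and sweeps out the class $e$. Since $n\ge6$, general position makes it an isotopy avoiding the other discs $D_l$. Extend it to an ambient isotopy fixing those discs, and compose $f$ with the final map. The new $f$ still permutes the $D_l$, and on
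$$H_3\Bigl(X,\partial_-X\cup\bigcup D_l\Bigr)=E\oplus\bigoplus\Z[\Delta_l]$$
we have $t^l[\Delta_0]=[\Delta_l]$ for $l<m$ and $t^m[\Delta_0]=[\Delta_0]+e$. So the lemma replaces $E$ by $E'$, and there is no homology in other degrees.

By Lemma~\ref{l:cores}, finitely many such steps make $E$ triangular.

\emph{Step 4.} If $E\neq0$, it contains some $\Pi_m$ with triangular quotient. Represent the standard basis of $\Pi_m$ by $3$-discs, as in Step~2. The lemma replaces $E$ by $E/\Pi_m$. Eventually $E=0$. Then $X$ is a product by Smale's theorem, and $(X,f)$ is tame by Cerf's theorem.
\end{proof}

We now add the squeeze.

\begin{proposition}\label{p:squeeze}
Let $P$ be a compact simply connected manifold of dimension at least $6$, with empty or simply connected boundary, and let $f:P\to\inte P$ be an embedding. Let $A\subset\inte f(P)$ be a compact submanifold of codimension zero whose components are simply connected and have simply connected boundaries. Suppose that $f(A)\subset\inte A$, that $f$ and $f|A$ are quasi-unipotent homotopy equivalences of $P$ and of $A$, and that $\chi(f)=\chi(f|A)$.

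Then there is a diffeomorphism $\theta$ of $P$, isotopic to the identity with compact support in $\inte P\setminus A$, such that $CR(f\theta)\setminus A$ is a finite invariant set of hyperbolic periodic points.
\end{proposition}

\begin{proof}
By van Kampen's theorem and excision, the components of $P\setminus\inte f(P)$ and of $A\setminus\inte f(A)$ are simply connected $h$-cobordisms, hence products. Let $X$ be obtained from $f(P)\setminus\inte A$ by removing a thin collar of its boundary. Then
$$P=A\cup C_-\cup X\cup C_+,$$
where $C_-$ and $C_+$ are collars of $\partial A$ and $\partial P$. Both $X$ and $f^{-1}(X)$ are complements of boundary collars in $P\setminus\inte A$. So there is $\theta_1$, isotopic to the identity with compact support in $\inte P\setminus A$, such that $f_1=f\theta_1$ preserves $X$. It also preserves $A\cup C_-$.

The pair $(X,f_1)$ is admissible, with $\partial_-X=X\cap C_-$, and $\chi(X,f_1)=\chi(f)-\chi(f|A)=0$. By Proposition~\ref{p:tame} and isotopy extension, we may choose $\theta_1$ so that $f_1|X$ preserves a Morse function $\varphi$. Extend $\varphi$ by $0$ over $A\cup C_-$ and by $1$ over $C_+$.

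Extend the field $-\operatorname{grad}\varphi$ from $X$ so that it points down the collars $C_\pm$ and vanishes only on $A$, at the critical points, and very near $\partial A\cup\partial P$. Let $\Phi$ be its flow and put $F=f_1\Phi_T$. For large $T$,
$$F(A\cup C_-)\subset\inte A\quad\text{and}\quad F(C_+\cap f(P))\subset\{\varphi<1\}.$$
Also, $\varphi(F(x))<\varphi(x)$ at each noncritical point with $\varphi(x)>0$ in $X$. Apply Proposition~\ref{p:BF} to $\inte A$, to $\{\varphi<1\}$, and to the sets $\{\varphi<c\}$ for regular values $c\in(0,1)$. Since $CR(F)\subset f(P)$, it follows that $CR(F)\setminus A$ is the set of critical points of $\varphi$, which $F$ permutes.

At these points $Df_1$ preserves the Hessian form of $\varphi$, and $D\Phi_T$ strictly decreases it on nonzero vectors. So the return derivatives have no eigenvalues of modulus one. Take $\theta=\theta_1\Phi_T$.
\end{proof}

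A \emph{block} for a lattice $E$ in $\R^d$, $d\ge6$, is a pair $(W,g)$ of the following kind. The domain $W\subset\R^d$ is a boundary connected sum of copies of $S^2\times D^{d-2}$, and $g$ is a diffeomorphism of $\R^d$ such that $g(W)\subset\inte W$ and $H_2(W)\simeq E$ as modules. Then $g|W$ is a homotopy equivalence and $\chi(g|W)=[E]$.

\begin{corollary}\label{c:insert}
Let $f$ be a quasi-unipotent diffeomorphism of a closed simply connected manifold of dimension $n\ge6$, and let $\chi(f)=[E_1]+\dots+[E_r]$. Let $(W_l,g_l)$ be blocks for the lattices $E_l$ in $\R^n$, with $g_l$ preserving orientation if and only if $f$ does. Then $f$ is isotopic to a diffeomorphism which coincides with $g_l$ on $W_l$ in $r$ disjoint charts and has only finitely many chain recurrent points outside $\bigcup W_l$.
\end{corollary}

\begin{proof}
By the disc theorem, isotope $f$ to coincide with $g_l$ on a ball containing $W_l$ in the $l$-th chart. Apply Proposition~\ref{p:squeeze} with $A=\bigcup W_l$.
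\end{proof}

\section{A self-similar model}\label{s:model}
Let $B\subset\R^d$ be the closed unit ball, $d\ge6$.

\begin{lemma}\label{l:block}
Every lattice $E$ has a block $(W,g)$ with $W\subset\inte B$ and $g(B)=B$. The map $g$ can be chosen to preserve or to reverse orientation.
\end{lemma}

\begin{proof}
Let $W$ be a thin neighborhood of a configuration of $\operatorname{rank}E$ disjoint $2$-spheres, joined by arcs into a tree. Choose a second such configuration in $\inte W$, whose spheres represent the columns of the matrix of $t$ on $E$. Since $d\ge6$, any two configurations are ambient isotopic in $\inte B$, by general position. To define $g$, shrink $W$ towards the first configuration, apply a linear reflection if desired, and move the result to the second configuration.
\end{proof}

Fix such a block and an odd $N\ge3$ with $[V_NE]=[E]$. Choose similarities $\alpha_1,\dots,\alpha_N$ of the same ratio $\sigma$ such that the balls $\alpha_i(B)$ are disjoint and lie in $\inte g(W)$. If $g$ preserves orientation, take homotheties $\alpha_i(w)=c_i+\sigma w$. Otherwise let the orientations of the $\alpha_i$ alternate. We call the sets $\alpha_i(W)$ \emph{slots}.

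\begin{proposition}\label{p:model}
There is a diffeomorphism $\theta$, isotopic to the identity with compact support in $\inte W$, such that $F=g\theta$ has the following properties.
\begin{enumerate}
\item On $W$ we have $F\alpha_i=\alpha_{i+1}$ for $1\le i<N$, and $F\alpha_N=\alpha_1g$.
\item The set $Z$ of points of $CR(F|W)$ whose forward orbits miss $\alpha_N(\inte W)$ is a finite invariant set of hyperbolic periodic points, disjoint from the slots.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $N$ is odd, the maps $\alpha_{i+1}\alpha_i^{-1}$ and $\alpha_1g\alpha_N^{-1}$ all have the orientation behavior of $g$. By the disc theorem, an isotopy supported in $\inte W$ changes $g$ to a map $f$ which satisfies the formulas in (1) on all of $B$.

Enlarge $W$ by thin collars to get domains $W=W_1,W_2,\dots,W_N\subset B$ with $W_i\subset\inte W_{i+1}$ and $g(W_N)\subset\inte W$. Put $A=\bigcup\alpha_i(W_i)$. Then $f(A)\subset\inte A$, $H_0(A)=\Pi_N$ and $H_2(A)=V_NE$. So
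$$\chi(f|A)=[V_NE]=[E]=\chi(f|W),$$
and Proposition~\ref{p:squeeze} applies with $P=W$. The resulting map $F$ agrees with $f$ on $A$. Every forward orbit in $A$ enters $\alpha_N(\inte W)$, so $Z=CR(F|W)\setminus A$.
\end{proof}

The return map of $F$ to a slot is a copy of $g$. We want to replace it by a copy of $F$, and to go on doing so at all scales.

\section{Diffeomorphisms of class $C^n$}\label{s:finite}

\begin{lemma}\label{l:finite}
Let $E$ be self-similar and let $(W,g)$ be a block for $E$ in $\R^n$ as in Lemma~\ref{l:block}. There is an isotopy $\Theta_t$ of $C^n$ diffeomorphisms, with compact support in $\inte W$ and $\Theta_0=id$, such that $h(g\Theta_1|W)=0$.
\end{lemma}

\begin{proof}
For every $N$, a fixed cube in $\inte g(W)$ contains $N$ disjoint balls of radius $\sigma=cN^{-1/n}$, where $c>0$ does not depend on $N$. So we can choose $N$ and the similarities $\alpha_i$ as in Section~\ref{s:model} with
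\begin{equation}\label{e:contr}
3\sigma^{1-n}<N.
\end{equation}
Let $F=g\theta$ be given by Proposition~\ref{p:model} and let $\theta_t$ be an isotopy from the identity to $\theta$. Take a compact $K\subset\inte W$ containing the slots and the support of this isotopy. Fix a smooth function $\tau$ from $[0,\frac12]$ onto $[0,1]$ such that $0\le\tau'\le3$ and $\tau'$ vanishes near the ends.

Consider the Banach space of continuous paths $(Y_t)_{0\le t\le1}$ of $C^n$ vector fields supported in $K$. Define an affine operator $\mathcal T$ on it as follows. For $t\ge\frac12$, let $(\mathcal TY)_t$ generate the isotopy $\theta_{\tau(t-1/2)}$. For $t\le\frac12$, put
$$(\mathcal TY)_t=\sum_{i=1}^N\frac{\tau'(t)}N\,(\alpha_i)_*Y_{(i-1+\tau(t))/N}.$$
The summands have disjoint supports, and $(\alpha_i)_*$ multiplies the norm of the $r$-th derivative by $\sigma^{1-r}$. By~\eqref{e:contr}, $\mathcal T$ is a contraction. Let $\Theta_t$ be the isotopy generated by its fixed point.

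Then $\Theta_1=\theta J$, where $J=\Theta_{1/2}$ is supported in the slots and
$$J\alpha_i=\alpha_i\Theta_{i/N}\Theta_{(i-1)/N}^{-1}\quad\text{on }W.$$
Put $G=g\Theta_1=FJ$. It maps each slot into the next one, and by Proposition~\ref{p:model}(1),
$$G^N\alpha_1=\alpha_1g\Theta_1=\alpha_1G\quad\text{on }W.$$
So the entropy of $G$ on the union of the slots is $h(G|W)/N$. An ergodic measure of $G|W$ which is not carried by this union gives it measure zero. Such a measure is $F$-invariant, and it is carried by the finite set $Z$. Hence $h(G|W)=h(G|W)/N$. As this number is finite, it is zero.
\end{proof}

\begin{theorem}\label{t:finite}
Every quasi-unipotent diffeomorphism $f$ of a closed simply connected manifold of dimension $n\ge6$ is isotopic to a $C^n$ diffeomorphism of zero topological entropy.
\end{theorem}

\begin{proof}
By Lemma~\ref{l:self}, $\chi(f)$ is a sum of classes of self-similar lattices. Take blocks $(W_l,g_l)$ for them from Lemma~\ref{l:block}, with the orientation behavior of $f$, and let $f'$ be given by Corollary~\ref{c:insert}. Precompose $f'$, inside each $W_l$, with the map $\Theta_1$ of Lemma~\ref{l:finite}. An ergodic measure of the resulting map is either carried by some $W_l$, or is $f'$-invariant and carried by a finite set. In both cases it has zero entropy.
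\end{proof}

\section{Diffeomorphisms of class $C^\infty$}\label{s:smooth}
In this section $d=6$, the lattice $E$ is self-similar, and $(W,g)$ is an orientation-preserving block for $E$ as in Lemma~\ref{l:block}. Fix $N$, homotheties $\alpha_i$ of ratio $\sigma\le\frac1{10}$, and $F$, $Z$ as in Section~\ref{s:model}. Indices of slots are now read modulo $N$, so $\alpha_0=\alpha_N$.

This time the whole change of the return map is made on the slot $\alpha_0(W)$. To keep it small, we shrink the next slot by a factor which grows with the scale. The limit is a non-invertible $C^\infty$ map $G$ with a flat critical point. It is made invertible by passing to the second order equation
$$x_{s+1}=G(x_s)+\mu(x_s-x_{s-1}),$$
where $\mu$ is a small invertible diagonal $6\times6$ matrix. We build into $G$ the corrections which make this equation renormalize exactly.

Let $\kappa$ be a diffeomorphism of $\R^6$ which on $\alpha_1(B)$ is the homothety with center $c_1$ and ratio $\frac12$. Choose it with support in $\inte g(W)$, away from the other balls $\alpha_i(B)$. For $j\ge0$ put
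$$F_j=\kappa^jF\kappa^{-j},\qquad\alpha_{j,i}=\kappa^j\alpha_i|B.$$
Thus $\alpha_{j,i}$ is a homothety of ratio $\sigma_{j,i}$, where $\sigma_{j,1}=2^{-j}\sigma$ and $\sigma_{j,i}=\sigma$ for $i\ne1$. Proposition~\ref{p:model}(1) holds for $F_j$ and the $\alpha_{j,i}$. By the chain rule, for each $r$ there is $C_r$ such that the $C^r$ norms of $\kappa^{\pm j}$ and $F_j$ on $B$ are at most $C_r^{j+1}$.

We have $F_j(W)=g(W)$, and there is a compact set $K$, with $g(W)\subset K\subset\inte W$, outside which every $F_j$ equals $g$. Choose $\rho>0$ so that the closed $(N+1)\rho$-neighborhood $K'$ of $K$ lies in $\inte W$ and the closed $2\rho$-neighborhood of $W$ lies in $B$. Let $\beta:\R^6\to[0,1]$ be smooth, supported in $\inte W$ and equal to $1$ on $K'$. Put
$$\mu_j=\mu^{N^j},\qquad\eta_{j,i}=\frac{\sigma_{j,i-1}}{\sigma_{j,i+1}}\,\mu_j,$$
$$S_j=I+\eta_{j,1}+\eta_{j,1}\eta_{j,2}+\dots+\eta_{j,1}\cdots\eta_{j,N-1}.$$
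For any fixed $C$, the numbers $C^{j+1}\|\mu_j\|$ tend to $0$ as $\mu\to0$, uniformly in $j$. We use this finitely many times, with constants independent of $\mu$, and we take $\mu$ small enough for all these uses. In particular, all $\eta_{j,i}$ and $S_j-I$ are small.

Let $\mathcal F$ be the set of smooth maps $G:W\to g(W)$ which agree with $g$ outside $K$. For $G\in\mathcal F$, define $\mathcal R_jG$ to be $F_j$ outside the sets $\alpha_{j,i}(W)$, and for $w\in W$ put
\begin{equation}\label{e:def}
\mathcal R_jG(\alpha_{j,i}(w))=\alpha_{j,i+1}(\Phi_i(w))-\beta(w)\mu_j\bigl(\alpha_{j,i}(w)-\alpha_{j,i-1}(w)\bigr).
\end{equation}
Here $\Phi_i=id$ for $i\ne0$, and
$$\Phi_0(w)=G(w)+\beta(w)(I-S_j^{-1})(w-G(w)).$$
For $w$ near $\partial W$, formula~\eqref{e:def} agrees with $F_j$. Since $\mu$ is small,
\begin{equation}\label{e:small}
|\Phi_0-G|\le\rho,\qquad\|\mu_j\|\diam W\le\tfrac12\rho\,\sigma_{j,i}\quad\text{for all }i,j.
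\end{equation}
So $\mathcal R_jG$ maps $\alpha_{j,i}(W)$ into $\alpha_{j,i+1}(B)$, and $\mathcal R_jG\in\mathcal F$.

\begin{lemma}\label{l:limit}
There are maps $G_j\in\mathcal F$ with $G_j=\mathcal R_jG_{j+1}$ for all $j\ge0$. The map $G_0:W\to W$ is homotopic to $g|W$.
\end{lemma}

\begin{proof}
For $G,G'\in\mathcal F$, the difference $G-G'$ is supported in $K$, where $\beta=1$. Hence
$$\mathcal R_jG-\mathcal R_jG'=2^{-j}\sigma\,S_j^{-1}(G-G')\circ\alpha_0^{-1}$$
on $\alpha_0(W)$, and this difference vanishes elsewhere. So $\mathcal R_j$ multiplies $C^r$ distances by at most $2^{1-j}\sigma^{1-r}$. After enlarging $C_r$, we also have $\|\mathcal R_lg-g\|_{C^r}\le C_r^{l+1}$. Therefore the $C^r$ distance between $\mathcal R_j\cdots\mathcal R_lg$ and $\mathcal R_j\cdots\mathcal R_{l-1}g$ is at most
$$C_r^{l+1}\prod_{p=j}^{l-1}\bigl(2^{1-p}\sigma^{1-r}\bigr).$$
For fixed $j$ and $r$ this is $2^{-l^2/2+O(l)}$, which is summable in $l$. So the limits $G_j=\lim_l\mathcal R_j\cdots\mathcal R_lg$ exist in the $C^\infty$ topology and satisfy the recursion.

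The maps $G_0$ and $F$ differ only on the slots, and both send $\alpha_i(W)$ into the ball $\alpha_{i+1}(B)\subset W$. Hence they are homotopic, and $F|W$ is homotopic to $g|W$.
\end{proof}

Let $\Lambda_j\subset W^\Z$ be the compact set of sequences satisfying
\begin{equation}\label{e:rec}
x_{s+1}=G_j(x_s)+\mu_j(x_s-x_{s-1}),\qquad s\in\Z,
\end{equation}
and let $T$ be the shift. Put
$$\Lambda_j^0=\{x\in\Lambda_j:x_s\in\alpha_{j,s}(K')\text{ for all }s\},\qquad\Lambda_j'=\bigcup_{p=0}^{N-1}T^p\Lambda_j^0.$$
The last union is disjoint. For $x\in\Lambda_j^0$ define $\pi(x)=(\alpha_0^{-1}(x_{mN}))_{m\in\Z}$, so that $\pi T^N=T\pi$.

\begin{lemma}\label{l:ren}
We have $\pi(\Lambda_j^0)\subset\Lambda_{j+1}$, and
$$\|x-x'\|_\infty\le\tfrac12\|\pi(x)-\pi(x')\|_\infty\quad\text{for }x,x'\in\Lambda_j^0.$$
\end{lemma}

\begin{proof}
We drop the index $j$ from $\alpha$, $\eta$ and $S$. Write $x_s=\alpha_s(w_s)$, $z_m=w_{mN}$ and $v_s=w_{s+1}-w_s$. Since $\beta(w_s)=1$, formulas~\eqref{e:def} and~\eqref{e:rec} give
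$$w_{s+1}=\Phi_s(w_s)+\eta_s(w_s-w_{s-1}).$$
That is, $v_s=\eta_sv_{s-1}$ if $N\nmid s$, and
$$v_{mN}=S^{-1}\bigl(G_{j+1}(z_m)-z_m\bigr)+\eta_0v_{mN-1}.$$
The first relation yields
$$z_{m+1}-z_m=Sv_{mN}\quad\text{and}\quad v_{mN-1}=\eta_1\cdots\eta_{N-1}v_{(m-1)N}.$$
All our matrices commute, and $\eta_0\eta_1\cdots\eta_{N-1}=\mu_j^N=\mu_{j+1}$. Multiplying the second relation by $S$, we get
$$z_{m+1}-z_m=G_{j+1}(z_m)-z_m+\mu_{j+1}(z_m-z_{m-1}).$$
So $\pi(x)\in\Lambda_{j+1}$.

For $0\le i<N$ we have $w_{mN+i}=z_m+L_i(z_{m+1}-z_m)$, where $L_i$ is a partial sum of $S$ multiplied by $S^{-1}$. Since $\|L_i\|\le2$, it follows that $\|x-x'\|_\infty\le5\sigma\|\pi(x)-\pi(x')\|_\infty$.
\end{proof}

\begin{lemma}\label{l:CR}
Let $\Gamma_j=CR(T|\Lambda_j)$. The set $\Gamma_j\setminus\Lambda_j'$ is finite, and $\pi(\Gamma_j\cap\Lambda_j^0)\subset\Gamma_{j+1}$.
\end{lemma}

\begin{proof}
Let $x\in\Lambda_j$ and $x_s\in\alpha_0(W)$. By~\eqref{e:def}, \eqref{e:small} and induction on $i$, for $1\le i\le N$ the point $x_{s+i}$ is the image under $\alpha_{j,i}$ of a point within $(i+1)\rho$ of $K$. Thus
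\begin{equation}\label{e:trap}
x_{s+i}\in\alpha_{j,i}(K')\quad\text{for }1\le i\le N.
\end{equation}
In particular, the open set $U=\{x\in\Lambda_j:x_0\in\alpha_0(\inte W)\}$ satisfies $T^N(\overline U)\subset U$. If in addition $x\in\Gamma_j$, then Proposition~\ref{p:BF}, applied to $T^N$, shows that $x_{s-mN}\in\alpha_0(W)$ for all $m\ge0$. By~\eqref{e:trap}, $x\in\Lambda_j'$.

So $\Gamma_j\cap\Lambda_j'$ consists exactly of the sequences in $\Gamma_j$ that visit $\alpha_0(W)$. It is closed, and it is open in $\Gamma_j$, being the trace of $\bigcup_pT^pU$. Hence the shift is chain recurrent on this set and on its complement $\Gamma''$ in $\Gamma_j$. The first of these facts and Lemma~\ref{l:ren} give $\pi(\Gamma_j\cap\Lambda_j^0)\subset\Gamma_{j+1}$.

It remains to show that $\Gamma''$ is finite. Choose $O$ and $\gamma$ for $F$ and $Z$ by Lemma~\ref{l:hyp}, with $O\subset\inte W$ disjoint from the slots. Decrease $\gamma$ so that Lemma~\ref{l:pseudo} holds for $F|W$, the open set $\alpha_0(\inte W)$ and $O$. These choices do not depend on $j$ or $\mu$.

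Let $x\in\Gamma''$ and put $u_s=\kappa^{-j}(x_s)$. Outside $\alpha_0(W)$ we have $|G_j-F_j|\le\|\mu_j\|\diam W$. So, for a constant $C$ independent of $j$ and $\mu$,
$$|u_{s+1}-F(u_s)|\le C^{j+1}\|\mu_j\|<\gamma/2.$$
Take a sufficiently fine periodic pseudo-orbit of $T$ through $T^sx$ in $\Gamma''$. The images under $\kappa^{-j}$ of its zeroth coordinates form a periodic $\gamma$-pseudo-orbit of $F$ through $u_s$, which misses $\alpha_0(W)$. Hence $u_s\in O$ for every $s$.

On $\kappa^j(O)$ we have $G_j=F_j$. Therefore $u_{s+1}=R(u_s,u_{s-1})$, where
$$R(u,u')=\kappa^{-j}\bigl(\kappa^jF(u)+\mu_j(\kappa^j(u)-\kappa^j(u'))\bigr).$$
By the bounds on the $C^2$ norms of $\kappa^{\pm j}$, the $C^1$ distance from $R(u,u')$ to $F(u)$ is at most $C^{j+1}\|\mu_j\|<\gamma$, after enlarging $C$. Lemma~\ref{l:hyp} shows that $\Gamma''$ is finite.
\end{proof}

Recall that the \emph{$N$-adic adding machine} is the translation by $1$ of the group $\varprojlim\Z/N^l$. It has zero entropy.

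\begin{proposition}\label{p:smoothblock}
Let $E$ be self-similar and $n\ge12$. Then $E$ has a block $(A,\Psi)$ in $\R^n$ such that $CR(\Psi|A)$ is the union of countably many periodic orbits and at most one adding machine. The map $\Psi$ can be chosen to preserve or to reverse orientation.
\end{proposition}

\begin{proof}
Extend $G_0$ by $g$ outside $W$, and define on $\R^6\times\R^6\times\R^{n-12}$
$$\Psi(x,y,z)=\bigl(G_0(x)+\mu(x-y),\ x,\ z/2\bigr).$$
This is a $C^\infty$ diffeomorphism, since $x$, $y$ and $z$ are recovered smoothly from the image. Its Jacobian has the sign of $\det\mu$, which we are free to choose. As $\mu$ is small, $\Psi$ maps $W\times B\times D^{n-12}$ into its interior. Let $A$ be this product with slightly rounded corners. By Lemma~\ref{l:limit}, $(A,\Psi)$ is a block for $E$.

The map $x\mapsto(x_0,x_{-1},0)$ conjugates $T|\Lambda_0$ to the restriction of $\Psi$ to its maximal invariant set in $A$. So it suffices to describe $\Gamma_0$.

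Let $\Lambda^{(l)}\subset\Lambda_0$ be the closed set of all $x$ with $\pi^j(x)\in\Lambda_j^0$ for $0\le j<l$. The sets $T^p\Lambda^{(l)}$, $0\le p<N^l$, are disjoint and are cyclically permuted by $T$. By Lemma~\ref{l:ren}, each has diameter at most $2^{-l}\diam W$ in the supremum norm. Hence
$$\Omega=\bigcap_l\bigcup_pT^p\Lambda^{(l)}$$
is empty or is conjugate to the $N$-adic adding machine. By Lemma~\ref{l:CR}, injectivity of $\pi$ and induction on $l$, the invariant set $\Gamma_0\setminus\bigcup_pT^p\Lambda^{(l)}$ is finite. So $\Gamma_0\setminus\Omega$ is a countable union of periodic orbits.
\end{proof}

\begin{theorem}\label{t:smooth}
Every quasi-unipotent diffeomorphism $f$ of a closed simply connected manifold of dimension $n\ge12$ is isotopic to a $C^\infty$ diffeomorphism $f'$ such that $CR(f')$ is the union of countably many periodic orbits and finitely many adding machines. In particular, $CR(f')$ is zero-dimensional and $h(f')=0$.
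\end{theorem}

\begin{proof}
Write $\chi(f)$ as in Lemma~\ref{l:self} and apply Corollary~\ref{c:insert} to the blocks of Proposition~\ref{p:smoothblock}. The blocks are trapping regions, so a chain recurrent point of $f'$ lying in a block is chain recurrent for the restriction to that block. This gives the description of $CR(f')$. It is a countable union of closed zero-dimensional sets, and each ergodic measure is carried by a periodic orbit or by an adding machine.
\end{proof}

\section{Final remarks and questions}
Theorem~\ref{t:smooth} and Yomdin's theorem together give a complete criterion.

\begin{corollary}\label{c:final}
For a diffeomorphism $f$ of a closed simply connected manifold of dimension at least $12$, the following conditions are equivalent:
\begin{enumerate}
\item $f$ is quasi-unipotent;
\item the infimum of the entropies of the $C^\infty$ diffeomorphisms isotopic to $f$ is zero;
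\item $f$ is isotopic to a $C^\infty$ diffeomorphism of zero entropy.
\end{enumerate}
\end{corollary}

Here are isotopy classes, of the kind considered in~\cite{SS} and~\cite{FS}, to which the Morse--Smale theory does not apply.

\begin{example}
Let $\mathfrak a$ be a non-principal ideal of $\mathcal O_{23}$. The class number is $3$ and the prime above $23$ is principal, so $[\mathfrak a]$ has order $3$ in $\mathcal G$ by~\cite{Le}. Let $n\ge6$ be even and let $(W,g)$ be an orientation-preserving block for $\mathfrak a$ in $\R^n$. Since $W\setminus\inte g(W)$ is a collar, $g$ gives a diffeomorphism of $W$. Its double $f$ is a diffeomorphism of the connected sum of $22$ copies of $S^2\times S^{n-2}$.

On $H_2$ it induces $\mathfrak a$. On $H_{n-2}$ it induces the contragredient lattice $\bar{\mathfrak a}^{-1}$, which is isomorphic to $\mathfrak a$ because complex conjugation inverts the class group. Hence $\chi(f)=2[\mathfrak a]\ne0$, and by~\cite{FS} no Morse--Smale diffeomorphism is isotopic to $f$. Our theorems give a diffeomorphism of zero entropy in this isotopy class, of class $C^\infty$ if $n\ge12$.
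\end{example}

The bound $12$ arises because Proposition~\ref{p:tame} needs six dimensions and the second order equation doubles this number.

\begin{question}
Does Corollary~\ref{c:final} hold in dimensions $6\le n\le11$? Does Theorem~\ref{t:finite} hold in dimensions $4$ and $5$?
\end{question}

\begin{question}
Suppose that $f$ is quasi-unipotent and $\chi(f)\ne0$. Can $f$ be isotopic to
\begin{enumerate}
\item a real-analytic diffeomorphism of zero entropy,
\item a $C^\infty$ diffeomorphism of zero entropy with finitely many periodic points?
\end{enumerate}
\end{question}

\end{document}
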